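\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\stat}[1]{\medskip\noindent{\bf #1}\quad}
\newcommand{\prf}[1]{\medskip\noindent{\it #1}\quad}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}\newcommand{\cX}{\mathcal X}
\newcommand{\FC}{\mathcal FC_b^\infty}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\M}{\mathbb M}\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\pp}{\mathbin{\prec\!\!\!\prec}}

\begin{document}
\title{\bf The Dirichlet form of the $\Phi^4_3$ model: cylinder functions are a core, but Markov uniqueness fails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
We prove that the Dirichlet form of the dynamical $\Phi^4_3$ model is the closure of the classical gradient form on cylinder functions. This holds for every coupling constant, on the torus and on $\R^3$, and it answers a question of R.~Zhu and X.~Zhu. We then show that Markov uniqueness, in the sense of the martingale problem for the renormalized equation, is false on the torus. Infinitely many diffusions are symmetric with respect to the $\Phi^4_3$ measure and are energy solutions of this equation. The dynamical $\Phi^4_3$ model is singled out among all weak solutions by the Kipnis--Varadhan inequality.

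\smallskip
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H17, 60J46, 81S20}

\noindent{\footnotesize{\bf Keywords}: $\Phi^4_3$ model, Dirichlet form, core, Markov uniqueness, energy solution}

\section{Introduction}

Let $\M$ be $\T^3=(\R/2\mathbb Z)^3$ or $\R^3$, and let $\lambda>0$, $m\in\R$. The $\Phi^4_3$ field on $\M$ is given formally by
$$\mu(dx)\propto\exp\Big(-\int_\M\big(|\nabla x|^2+mx^2+\tfrac\lambda2x^4\big)dy\Big)\prod_{y\in\M}dx(y).$$
Its stochastic quantization [PW81] is the equation
$$d\Phi=(\Delta\Phi-m\Phi-\lambda\Phi^3)dt+dW,\eqno(1.1)$$
where $W$ is a cylindrical Wiener process on $H=L^2(\M)$ and the cube has to be renormalized. The corresponding gradient form is
$$\bar\cE(f,g)=\frac12\int\la Df,Dg\ra d\mu,\qquad f,g\in\FC,\eqno(1.2)$$
where $\FC$ is the space of smooth cylinder functions and $D$ is the $H$-gradient.

In two dimensions the relation between (1.1) and (1.2) is well understood. Weak solutions were obtained from (1.2) in [AR91], strong solutions were constructed in [DD03], and the two were identified in [RZZ17]. The generator is essentially self-adjoint on $\FC$, and hence Markov unique, both on the torus [DD20] and on the plane [Nag26].

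In three dimensions the method of [AR91] does not apply (see [ALZ06]). Equation (1.1) was solved locally in [Hai14, CC18], globally on the torus in [MW17], and as a Markov process on $\R^3$ in [DHYZ25]. For the torus and small $\lambda$, R.~Zhu and X.~Zhu [ZZ18] constructed the Dirichlet form $(\cE,D(\cE))$ of the solution $\Phi$ and proved that it extends (1.2). So (1.2) is closable, and its closure has a diffusion of its own. In [ZZ18, Remark 1.7] they ask whether this diffusion is $\Phi$, and they point to the open problem of Markov uniqueness. To our knowledge neither question has been settled since (cf.\ the account in [Nag26]). Our first result answers the first one, with no restriction on the coupling or the volume.

\stat{Theorem 1.1} Let $\lambda>0$, $m\in\R$ and $\M\in\{\T^3,\R^3\}$. Let $\mu$ be any probability measure with respect to which $\Phi$ is symmetric, and let $(\cE,D(\cE))$ be the Dirichlet form of $\Phi$ on $L^2(\mu)$. Then $(\bar\cE,\FC)$ is closable and its closure is $(\cE,D(\cE))$. This form is quasi-regular, and its diffusion has the law of $\Phi$ for $\mu$-a.e.\ starting point.
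\medskip

On $\T^3$ the only such $\mu$ is the $\Phi^4_3$ measure. On $\R^3$ the theorem covers every limit point of the periodic $\Phi^4_3$ measures, also at low temperature. The main step is a Lipschitz estimate for the flow which is uniform in the volume and in the initial data (Proposition 3.2). For small $\lambda$ an estimate of this kind, with decay in time, is proved in [DHYZ25]. As there, we use the idea of [KT22] of restarting the noise at stopping times. We restart along a Feynman--Kac path, so that only one small ball matters at a time.

From now on in this introduction $\M=\T^3$. Markov uniqueness usually refers to the generator $L$ restricted to $\FC$. Here that restriction does not exist.

\stat{Proposition 1.2} If $f\in\FC\cap D(L)$, then $\cE(f,f)=0$. Moreover, for $0\ne h\in C^\infty(\T^3)$ the operator $\partial_hf=\la Df,h\ra$ on $\FC$ is not closable in $L^2(\mu)$.
\medskip

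What remains meaningful is the martingale problem. Fix a radial $\hat\rho\in C_c^\infty(\R^3)$ with $\hat\rho(0)=1$, and let $\rho_\eps*$ be the Fourier multiplier $\hat\rho(\eps k)$, $k\in\pi\mathbb Z^3$. For $h\in C^\infty(\T^3)$ put
$$\beta^h_\eps(x)=\la x,(\Delta-m)h\ra-\lambda\big\la(\rho_\eps*x)^3-3C_0^\eps\rho_\eps*x+9\lambda C_1^\eps x,\ h\big\ra,$$
where, with $\la k\ra^2=1+|k|^2$,
$$C_0^\eps=2^{-4}\sum_k\frac{\hat\rho(\eps k)^2}{\la k\ra^2},\qquad
C_1^\eps=2^{-7}\sum_{k_1,k_2}\frac{\hat\rho(\eps k_1)\hat\rho(\eps k_2)\hat\rho(\eps(k_1+k_2))}{\la k_1\ra^2\la k_2\ra^2(\la k_1\ra^2+\la k_2\ra^2+\la k_1+k_2\ra^2)}.$$
A \emph{weak solution} is a continuous adapted process $X$ in $E=H^{-3}(\T^3)$ such that $X_t$ has law $\mu$ for all $t$ and, for some cylindrical Wiener process $W$ of the filtration and all smooth $h$,
$$\la X_t-X_0,h\ra=\lim_{\eps\to0}\int_0^t\beta^h_\eps(X_s)ds+\la W_t,h\ra.\eqno(1.3)$$
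The limit is in probability, locally uniformly in $t$. We call $X$ an \emph{energy solution} if in addition the limit has zero quadratic variation, and each time reversal $(X_{T-t})_{t\le T}$ has all these properties too. Up to a finite change of $m$, these are equation (5.1) and the notion in Remark 5.2 of [ZZ18], where the limit is taken almost surely along a subsequence. For the KPZ equation energy solutions are unique [GP18]. For $\Phi^4_3$ uniqueness fails, even among symmetric diffusions.

\stat{Theorem 1.3} Let $\lambda>0$, $m\in\R$, $f\in\FC$ and $\eta>0$. There is a conservative $\mu$-symmetric diffusion $X$ on $E$ with the following properties.

i) Its Dirichlet form is quasi-regular and extends $(\cE,D(\cE))$.

ii) Started from $\mu$, it is an energy solution.

iii) Started from $\mu$, it satisfies $\sup_{t\ge0}|f(X_t)-f(X_0)|\le\eta$ almost surely.

\noindent In particular, infinitely many diffusions with different laws satisfy i) and ii).
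\medskip

There is no conflict with [Hai14, CC18], where uniqueness is proved among solutions with a prescribed local expansion. The last result says what must be added to (1.3). For $F\in L^2(\mu)$ let $\|F\|_{-1,\mu}$ be the supremum of $\int Ff\,d\mu$ over $f\in\FC$ with $\bar\cE(f,f)+\int f^2d\mu\le1$.

\stat{Theorem 1.4} A weak solution $X$ has the law of $\Phi$ started from $\mu$ if and only if for every $T>0$ there is $C_T$ such that
$$\EE\sup_{t\le T}\Big|\int_0^tF(X_s)ds\Big|\le C_T\|F\|_{-1,\mu},\qquad F\in L^2(\mu).\eqno(1.4)$$

\stat{Remark 1.5} Proposition 1.2 and Theorem 1.3 have a common cause. Under $\mu$ the function $\beta^h_\eps$ is at most of order $|\log\eps|^{1/2}$, while a shift by $h$ changes it by a multiple of $|\log\eps|$. Hairer used this mismatch to show that $\mu$ is singular with respect to its smooth translates ([A+26, Question 1], see also [HKN24]). We iterate it, in the spirit of convex integration, and obtain a continuous function $u$ close to $f$ such that reflection at almost every level set of $u$ leaves no trace in (1.3). The reflected processes are then glued along a Cantor set of levels, a device taken from the work of Li and Ying on one-dimensional Brownian motion [LY16]. Theorem 1.4 follows the duality argument of [GP20, GPP24], with Theorem 1.1 as the new input. We do not treat the analogues of Theorems 1.3 and 1.4 on $\R^3$.
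\medskip

Section 2 contains a local estimate for the solution, and Section 3 the Lipschitz estimate. Theorem 1.1 is proved in Section 4. In Section 5 we study $\beta^h_\eps$ and prove Proposition 1.2. Theorems 1.3 and 1.4 are proved in Sections 6 and 7. The appendices concern paraproducts, the stochastic terms and gradient Dirichlet forms.

\medskip\noindent Notations: $\la\cdot,\cdot\ra$ and $|\cdot|$ are the inner product and norm of $H$. We write $\|\cdot\|_\alpha$ for the norm of $\cC^\alpha=B^\alpha_{\infty,\infty}(\T^3)$ and $\|\cdot\|_\infty$ for the supremum norm. $B_r$ is the ball of radius $r$ about $0$. Functions on tori are identified with periodic functions. We fix $\kappa=10^{-4}$. On $\T^3$ let $\cX=\cC^{-1/2-\kappa}$. On $\R^3$ let $\cX$ be the corresponding space with weight $\la y\ra^{-\kappa}$, and let $E$ be $H^{-3}$ with weight $\la y\ra^{-2}$. Replacing $\kappa$ by $\kappa/2$ gives a space $\cX_0$ which is compactly embedded in $\cX$. The elements of $\FC$ are the functions
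$$f=F(\la\cdot,\varphi_1\ra,\dots,\la\cdot,\varphi_d\ra),\qquad F\in C_b^\infty(\R^d),\ \varphi_i\in C_c^\infty(\M).\eqno(1.5)$$
We write $f_i$, $f_{ij}$ for $\partial_iF$, $\partial_i\partial_jF$ at the same arguments, so that $Df=\sum_if_i\varphi_i$. Finally, $\cE_1=\cE+(\cdot,\cdot)_{L^2(\mu)}$, and $P_t$ is the semigroup of $\Phi$.

\section{A local estimate}

Let $\ell\ge2$ be an integer and $\delta\in(0,1]$. Let $W^\delta$ be an $\ell$-periodic cylindrical Wiener process, mollified in space with an even kernel supported in $B_{\delta/4}$. For smooth $\ell$-periodic $x$ consider
$$d\Phi^\delta=\big[(\Delta-m)\Phi^\delta-\lambda(\Phi^\delta)^3+(3\lambda a-9\lambda^2b)\Phi^\delta\big]dt+dW^\delta,\qquad\Phi^\delta_0=x.\eqno(2.1)$$
Whatever $\ell$ is, we build the stochastic terms on $\T^3$. Restrict the unmollified noise to $(-1,1)^3$, extend it $2$-periodically, and extend it to negative times by an independent noise. Let $\tilde W^\delta$ be the mollification of the result. It agrees with $W^\delta$ on $[0,\infty)\times B_{3/4}$. With $\cL=\partial_t-\Delta+1$, define stationary processes by
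$$\cL Z=\partial_t\tilde W^\delta,\quad Z_2=Z^2-a,\quad Z_3=Z^3-3aZ,\quad\cL K=Z_2,\quad\cL Y=Z_3,$$
where $a=\EE Z^2$. Put $b=\EE[KZ_2]$ and
\begin{align*}
C_W(T)=\sup_{t\in[0,T]}\big[&\|Z\|_{-\frac12-\kappa}+\|Z_2\|_{-1-\kappa}+\|K\|_{1-\kappa}+\|Y\|_{\frac12-\kappa}+\|Y\circ Z\|_{-\kappa}\\
&+\|K\circ Z_2-b\|_{-\kappa}+\||\nabla K|^2-b\|_{-\kappa}+\|Y\circ Z_2-3bZ\|_{-\frac12-\kappa}\big]\\
&+\|K\|_{C^{1/6}([0,T];L^\infty)}+\|Y\|_{C^{1/6}([0,T];L^\infty)}.\tag{2.2}
\end{align*}
Fix a smooth $\chi$ with values in $[0,1]$, supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. For $\ell=2$ we also allow $\chi\equiv1$. Set
$$v=\Phi^\delta-Z,\qquad w=v+\lambda Y,\qquad\Theta_T=2+C_W(T)+\sup_{t\le T}\ \sqrt t\sup_{{\rm supp}\chi}|v_t|.$$
We use the following known results.

\smallskip
(K1) \emph{Moments.} The terms in (2.2) converge as $\delta\to0$, and all moments of $C_W(2)$ are bounded uniformly in $\delta$ [CC18, MWX17, JP23]. By the space-time localisation bound [MoW20, Theorem 2.1] (see also the appendix of [DHYZ25]), all moments of $\Theta_2$ are bounded uniformly in $\delta$, $\ell$ and $x$.

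(K2) \emph{The limit.} On $\T^3$ [Hai14, MW17] and on $\R^3$ [DHYZ25, Theorem 2.5] there is a Markov process $\Phi$ on $\cX$ with continuous paths in $E$. For $t>0$ we have $\Phi_t(x)\in\cX_0$, and $x\mapsto\Phi_t(x)$ is continuous on $\cX$. On $\T^3$, $\Phi_t(x)$ is the limit in probability of (2.1) as $\delta\to0$. On $\R^3$ it is the limit in probability, as $\ell\to\infty$, of the $\ell$-periodic solutions driven by the periodized noise, whenever their initial data converge to $x$ in $\cX$.

(K3) \emph{Symmetric measures.} On each torus the lattice measures are tight [GH21] and the reversible lattice dynamics converge [HM18, ZZ18a]. So $\Phi$ has a symmetrizing measure, and this is its only invariant probability measure [HS22]. These measures are tight in $\cX$ as $\ell\to\infty$ [DHYZ25, Theorem 2.4], and by (K2) their limit points are symmetrizing on $\R^3$.

\smallskip
In [DHYZ25] the mass is adjusted through a finite change of the renormalization constant, and that constant depends on $\ell$. In our notation this lets $m$ vary in a bounded set. All constants in Sections 2 and 3 are uniform in such $m$, and in $\delta$, $\ell$ and $x$.

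On ${\rm supp}\,\chi$ we have $(\Phi^\delta)^3-3a\Phi^\delta+9\lambda b\Phi^\delta=Z_3+\cR$ and $\cL w=-\lambda\cR+(1-m)\Phi^\delta$, where
$$\cR=3(Z_2w+3\lambda bv)-3\lambda(Z_2Y-3bZ)+3Zv^2+v^3.\eqno(2.3)$$
Put $\zeta=\chi^2$. We regard $\hat v=\zeta v$ and $\hat w=\zeta w$ as functions on $\T^3$ and define $w^\sharp=\hat w+3\lambda\hat v\prec K$. Then
\begin{align*}
Z_2\hat w+3\lambda b\hat v&=\hat w\prec Z_2+Z_2\prec\hat w+w^\sharp\circ Z_2-3\lambda\,{\rm com}(\hat v,K,Z_2)-3\lambda\hat v(K\circ Z_2-b),\\
Z_2Y-3bZ&=Y\prec Z_2+Z_2\prec Y+(Y\circ Z_2-3bZ),\\
\zeta Zv^2&=(\zeta w^2)Z-2\lambda\hat w(YZ)+\lambda^2\zeta(Y^2Z),\\
Y^2\circ Z&=2\,{\rm com}(Y,Y,Z)+2Y(Y\circ Z)+(Y\circ Y)\circ Z.\tag{2.4}
\end{align*}
By Lemma A.1, $YZ$ and $Y^2Z$ are bounded in $\cC^{-1/2-\kappa}$ by a polynomial in $C_W(T)$.

\stat{Proposition 2.1} There is $C$ such that for $0<t\le T\le2$
$$t^{5/6}\|\hat w_t\|_{2/3}+t^{9/8}\|w^\sharp_t\|_{5/4}\le C\Theta_T^C.$$

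\prf{Proof} Here $\lesssim$ hides a factor $C\Theta_T^C$, and $v,w$ are set to zero outside ${\rm supp}\,\chi$. The quantity $S=1+\sup_{t\le T}t^{9/8}\|w_t^\sharp\|_{5/4}$ is finite, since everything is smooth in space. The supremum norms of $v_t$, $w_t$, $w_t^\sharp$ and the norm $\|\hat v_t\prec K_t\|_{1-\kappa}$ are $\lesssim t^{-1/2}$. Interpolation gives
$$\|w_t^\sharp\|_{9/8}\lesssim S^{9/10}t^{-17/16},\qquad\|\hat v_t\|_{1/3}+\|\hat w_t\|_{2/3}\lesssim S^{9/10}t^{-5/6}.\eqno(2.5)$$
We also have
$$\|\zeta w^2\|_{2/3}\le C\|w\|_\infty(\|\hat w\|_{2/3}+\|w\|_\infty),\qquad\|\chi w\|_{1/3}\le C(\|\hat w\|_{2/3}+\|w\|_\infty).\eqno(2.6)$$
To see this, write $[g]=g(y)-g(y')$ and $d=|y-y'|\le1$. The first bound follows from $[\zeta w^2]=[\hat w](w(y)+w(y'))-[\zeta]w(y)w(y')$. For the second, if $\chi(y)\le d^{1/3}$ then $|[\chi w]|\le Cd^{1/3}\|w\|_\infty$. Otherwise divide the identity $\chi(y)[\chi w]=[\hat w]-[\chi]\chi(y')w(y')$ by $\chi(y)$.

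Since $\cL\hat w=\zeta\cL w-4\nabla\cdot(\chi w\nabla\chi)+w\Delta\zeta$, we obtain from (2.3) and (2.4)
$$\cL\hat w=-3\lambda\hat v\prec Z_2+F_1+F_2,\qquad F_1=-\lambda\zeta v^3-3\lambda\big(Z\prec(\zeta w^2)+Z\circ(\zeta w^2)\big).$$
Here $F_2$ collects all other terms, including a multiple of $\zeta(Y\prec Z_2)-(\zeta Y)\prec Z_2$. By Lemma A.1,
\begin{align*}
\|F_1\|_\infty&\lesssim\|v\|_\infty^3+\|\zeta w^2\|_{2/3}\lesssim S^{9/10}t^{-3/2},\\
\|F_2\|_{-7/10}&\lesssim1+\|w\|_\infty^2+\|\hat w\|_{2/3}+\|\hat v\|_{1/3}+\|\chi w\|_{1/3}+\|w^\sharp\|_{9/8}\lesssim S^{9/10}t^{-9/8}.
\end{align*}
Fix $t$ and let $I=[t/2,t]$. Lemma A.2 gives $\|\hat w\|_I\lesssim S^{9/10}t^{-9/8}$, and the same follows for $\hat v=\hat w-\lambda\zeta Y$. On $I$ put $\tilde w=\hat w+3\lambda\hat v\pp K$. By Lemma A.3,
$$\sup_I\big(\|\tilde w-w^\sharp\|_{5/4}+\|\cL\tilde w-F_1\|_{-7/10}\big)\lesssim S^{9/10}t^{-9/8}.$$
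As $5/4+7/10<2$, Duhamel's formula for $\tilde w$ on $I$ yields
$$\|w_t^\sharp\|_{5/4}\lesssim t^{-5/8}\|w^\sharp_{t/2}\|_\infty+t^{3/8}\sup_I\|F_1\|_\infty+S^{9/10}t^{-9/8}\lesssim S^{9/10}t^{-9/8}.$$
Thus $S\lesssim S^{9/10}$, so $S\lesssim1$. The bound on $\hat w$ follows from (2.5).\fin

We need finite rank approximations of the identity. On $\T^3$ let $\Pi_nx=\rho_{1/n}*x$. On $\R^3$ let $\Pi_nx$ be $\rho_{1/n}*$ applied to the $n$-periodization of $\chi(\cdot/n)x$. In both cases $\Pi_nx$ is a trigonometric polynomial whose coefficients have the form $\la x,\varphi\ra$ with $\varphi\in C_c^\infty(\M)$. Moreover,
$$\Pi_nx\to x\ \hbox{ in }\cX\ \hbox{ for }x\in\cX_0,\qquad\int_{\R^3}|\Pi_nh(y)|e^{-|y|}dy\le C|h|\ \hbox{ for }h\in H.\eqno(2.7)$$
Indeed, $\Pi_nx$ is bounded in $\cX_0$ and converges as a distribution, and the $L^2$-norm of $\Pi_nh$ on any unit cube is at most $C|h|$.

\stat{Lemma 2.2} For $h\in C_c^\infty(\M)$ there is $C_h$ such that for all $x\in\cX_0$ and $t\le1$
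$$\EE\la\Phi_{1+t}(x)-\Phi_1(x)-W_{1+t}+W_1,h\ra^2\le C_ht^{3/2}.$$

\prf{Proof} By a partition of unity and translation invariance we may assume ${\rm supp}\,h\subset B_{1/4}$. For (2.1) the pairing equals $\int_1^{1+t}\la(\Delta-m)\Phi^\delta-\lambda\cR-\lambda Z_3,h\ra ds$. By (2.3), (2.4) and Proposition 2.1, the first two terms contribute at most $C_h\Theta_2^Ct$. The third is estimated in Lemma B.2. We conclude by (K1), (K2), (2.7) and Fatou's lemma.\fin

\section{A Lipschitz estimate}

In this section $\chi$ is supported in $B_{1/2}$. The linearization of (2.1) is $\partial_tJ=\Delta J+VJ$, with
$$V=-3\lambda(\Phi^\delta)^2+3\lambda a-9\lambda^2b-m.$$
Dropping the term $-3\lambda v^2$, we see that on $B_{1/4}$
$$V\le\bar V:=-3\lambda Z_2-9\lambda^2b-m-6\lambda Z\hat v.$$
Fix $\psi_0\in C^\infty(\T^3)$ with $\psi_0\ge1$, $\psi_0(0)=1$ and $\psi_0=100$ on $\partial B_{1/4}$.

\stat{Lemma 3.1} For every $R$ there is $t_0\in(0,1]$ with the following property. If $0<T\le t_0$ and $\Theta_T\le R$, then there is $\psi\in C^{1,2}([0,T]\times\T^3)$ such that $|\psi-\psi_0|\le\frac12$ and $(\partial_s+\Delta+V)\psi\le0$ on $[0,T]\times B_{1/4}$.

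\prf{Proof} Let $\psi$ be the classical solution of $(\partial_s+\Delta+\bar V)\psi=0$ with $\psi(T)=\psi_0$. It suffices to prove $|\psi-\psi_0|\le\frac12$. Implicit constants now depend on $R$.

We use an exponential transform as in [HL15, JP23]. Put $\Gamma=3\lambda K$ and $\Psi=e^{-\Gamma}\psi$. From $\partial_s\Gamma=\Delta\Gamma-\Gamma+3\lambda Z_2$ we get
$$\Psi_s=e^{(T-s)\Delta}\Psi_T+\int_s^Te^{(r-s)\Delta}\big(2\nabla\cdot(\Psi\nabla\Gamma)+q\Psi\big)_rdr,\eqno(3.1)$$
where $q=9\lambda^2(|\nabla K|^2-b)-\Gamma-m+6\lambda^2\zeta YZ-6\lambda Z\hat w$. Let $q_2=-6\lambda(Z\prec\hat w+Z\circ\hat w)$ and $q_1=q-q_2$. By Proposition 2.1, $\|q_1(r)\|_{-11/20}\lesssim r^{-1/2}$ and $\|q_2(r)\|_\infty\lesssim r^{-5/6}$. With $N(\Psi)=\sup_{s\le T}(\|\Psi_s\|_\infty+s^{3/10}\|\Psi_s\|_{3/5})$, Lemma A.1 gives at time $r$
$$\|\nabla\cdot(\Psi\nabla\Gamma)\|_{-11/10}\lesssim r^{-3/10}N(\Psi),\qquad\|\Psi\prec q_1\|_{-11/20}\lesssim r^{-1/2}N(\Psi),$$
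$$\|q\Psi-\Psi\prec q_1\|_\infty\lesssim r^{-5/6}N(\Psi).$$
Each of these terms is bounded in $\cC^{-\alpha}$ (or in $L^\infty$, with $\alpha=0$) by $r^{-\nu}N(\Psi)$, where $\nu\ge\frac3{10}$ and $\frac\alpha2+\nu\le\frac9{10}$. Since $r\ge\max(s,r-s)$,
$$\int_s^T\big(1+s^{3/10}(r-s)^{-3/10}\big)(r-s)^{-\alpha/2}r^{-\nu}dr\le2\int_s^T(r-s)^{-\alpha/2-\nu}dr\le20T^{1/10}.$$
So the integral in (3.1) has $N$-norm $\lesssim T^{1/10}N(\Psi)$. Also $\|\Psi_T\|_{3/5}\lesssim1$. For small $t_0$ it follows that $N(\Psi)\lesssim1$ and $\|\Psi_s-\Psi_T\|_\infty\lesssim T^{1/10}$. Together with $\|\Gamma_s-\Gamma_T\|_\infty\lesssim T^{1/6}$ this gives $\|\psi_s-\psi_0\|_\infty\lesssim T^{1/10}$.\fin

\stat{Proposition 3.2} There is $\gamma<\infty$ such that for all $\delta$, $\ell$, $t$ and all smooth $\ell$-periodic $x,x'$
$$\EE\int_{\R^3}|\Phi^\delta_t(x)-\Phi^\delta_t(x')|(y)\,e^{-|y|}dy\le12e^{\gamma t}\int_{\R^3}|x-x'|(y)\,e^{-|y|}dy.$$

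\prf{Proof} Let $\xi$ be an independent Brownian motion in $\R^3$ with generator $\Delta$ and $\xi_0=0$. Put
$$A_t=\int_0^tV(s,\xi_s)ds,\qquad Q(t)=e^{-\gamma t}\sup_x\EE e^{A_t+|\xi_t|}.$$
For fixed $\delta$ the function $Q$ is locally bounded, because $V$ has a deterministic upper bound. By the Feynman--Kac formula, a solution of the linearized equation satisfies
$$\int|J_t(y)|e^{-|y|}dy\le\int|J_0(z)|\,e^{-|z|}\,\EE_\xi\exp\Big(\int_0^tV(s,z+\xi_s)ds+|\xi_t|\Big)dz.$$
We integrate this along the segment from $x$ to $x'$. By translation invariance it then suffices to show $Q\le12$.

By (K1) choose $R$ with $P(\Theta_1\ge R)\le\frac1{40}$. Take $t_0$ from Lemma 3.1, and $\gamma$ with $e^{-\gamma t_0}\le\frac1{40}$. The process $\Theta$ is continuous and adapted, so
$$\tau=t_0\wedge\inf\{t:\Theta_t\ge R\},\qquad\sigma=\tau\wedge\inf\{t:|\xi_t|=1/4\}$$
are stopping times of the joint filtration of the noise and $\xi$. We have $\EE e^{-\gamma\tau}\le\frac1{20}$.

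Freeze the noise. If $\tau>0$, apply Lemma 3.1 with $T=\tau$. Then $e^{A_s}\psi(s,\xi_s)$, stopped at $\sigma$, is a supermartingale with respect to $\xi$, and it starts from a value at most $\frac32$. Hence
$$\EE_\xi e^{A_{\sigma\wedge t}}\le3\ \hbox{ for all }t,\qquad\EE_\xi[e^{A_\sigma};\sigma<\tau]\le\tfrac1{50}.$$
Both bounds are trivial if $\tau=0$. Since $e^{1/4}<2$, we get
$$\EE e^{A_\sigma+|\xi_\sigma|-\gamma\sigma}\le2\big(\tfrac1{50}+3\EE e^{-\gamma\tau}\big)\le\tfrac12.$$
After time $\sigma$, and seen from the point $\xi_\sigma$, the process $\Phi^\delta$ solves (2.1) with smooth initial data and a fresh noise. The strong Markov property therefore gives
$$Q(t)\le\sup_x\Big(\EE[e^{A_t+|\xi_t|};\sigma>t]+\EE[e^{A_\sigma+|\xi_\sigma|-\gamma\sigma}]\sup_{s\le t}Q(s)\Big)\le6+\frac12\sup_{s\le t}Q(s).$$
Thus $Q\le12$.\fin

\section{Identification of the domain}

\prf{Proof of Theorem 1.1} The measure $\mu$ is invariant, so $\mu(\cX_0)=1$. By path continuity $P_t$ is strongly continuous on $L^2(\mu)$. Start $\Phi$ from $\mu$ and let $f\in\FC$. By Lemma 2.2 and Taylor's formula,
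$$\big\|f(\Phi_{1+t})-f(\Phi_1)-\la Df(\Phi_1),W_{1+t}-W_1\ra\big\|_{L^2(\Omega)}\le C_ft^{3/4}.$$
Hence, as $t\to0$,
$$\frac1t\int(f-P_tf)f\,d\mu=\frac1{2t}\EE\big(f(\Phi_{1+t})-f(\Phi_1)\big)^2\longrightarrow\frac12\int|Df|^2d\mu.$$
So $\FC\subset D(\cE)$ and $\cE=\bar\cE$ on $\FC$. In particular $\bar\cE$ is closable.

Let $D_0$ be the closure of $\FC$ in $D(\cE)$. We show that $P_t$ maps into $D_0$. This way of passing from a Lipschitz bound to a core is standard; see [FCWD26, Lemma B.5] for a one-dimensional model. Fix $t>0$ and $f\in\FC$. By Proposition 3.2 and (K2), for smooth $x,x'$ on $\M$ with a common integer period,
$$|P_tf(x)-P_tf(x')|\le C_{f,t}\int_{\R^3}|x-x'|(y)e^{-|y|}dy.$$
On $\R^3$ we let $\ell\to\infty$ along multiples of that period. By (2.7), the functions $g_n=(P_tf)\circ\Pi_n$ satisfy $|g_n(x+h)-g_n(x)|\le C|h|$ with $C$ independent of $n$. Thus $g_n$ has the form (1.5), with orthonormal $\varphi_i$ and a bounded $C$-Lipschitz function $F$. Mollifying $F$ gives $\tilde g_n\in\FC$ with $|D\tilde g_n|\le C$ and $\|\tilde g_n-g_n\|_\infty\le1/n$.

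Since $P_tf$ is bounded and continuous on $\cX$, (2.7) shows that $\tilde g_n\to P_tf$ in $L^2(\mu)$. The sequence is bounded in the Hilbert space $D_0$, so $P_tf\in D_0$. Now $P_t$ is bounded from $L^2(\mu)$ to $D(\cE)$, and $\FC$ is dense in $L^2(\mu)$. Hence $P_tL^2(\mu)\subset D_0$. For $g\in D(\cE)$ we have $P_tg\to g$ in $D(\cE)$ as $t\to0$, and so $D_0=D(\cE)$.

Quasi-regularity follows from Theorem C.1. Two continuous Markov processes with the same semigroup on $L^2(\mu)$ have the same law for $\mu$-a.e.\ starting point.\fin

\section{The renormalized drift}

For the rest of the paper $\M=\T^3$, $\theta=\kappa/2$ and $\|h\|_*=\|h\|_{C^6}$. The norm $\|\cdot\|_{L^p}$ refers to $\mu$ unless another space is shown. By Theorem 1.1, $D$ extends to a closed operator on $D(\cE)$, and $\|\cdot\|_{-1,\mu}$ is the norm of the dual of $D(\cE)$.

\stat{Proposition 5.1} For smooth $h,\varphi$ and for $\eps\in(0,1]$, $J\ge1$, $f\in D(\cE)$,
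\begin{gather*}
\Big\|\sup_{e^{-J}\le\eps\le1}|\beta^h_\eps|\Big\|_{L^2}\le C\sqrt J\,\|h\|_*,\tag{5.1}\\
\big\|\partial_h\beta^\varphi_\eps+9\lambda^2C_1^\eps\la h,\varphi\ra\big\|_{L^2}\le C\|h\|_*\|\varphi\|_*,\tag{5.2}\\
\Big|\int\big(f\beta^h_\eps+\tfrac12\partial_hf\big)d\mu\Big|\le C\eps^\theta\|h\|_*\,\cE_1(f,f)^{1/2}.\tag{5.3}
\end{gather*}

An integration by parts formula of this type, for cylinder functions and without a rate, is in [GH21]. We will need the rate.

\prf{Proof} Start $\Phi$ from $\mu$, and use Section 2 with $\ell=2$ and $\chi\equiv1$. By (K2), $\Phi$ is a limit of solutions of (2.1) with data $\Pi_n\Phi_0$ and suitable $\delta_n\to0$. From now on $Z,Z_2,K,Y,v,w,w^\sharp$ denote the limits. By Proposition 2.1 and (K1), all moments of $\|w_t\|_{2/3}$ and $\|w_t^\sharp\|_{5/4}$ are bounded for $t\in[1,2]$. By interpolation the approximations converge in $\cC^{3/5}$ and $\cC^{9/8}$ respectively, in every $L^p(\Omega)$. So $\cR$ converges in $\cC^{-2}$. Its limit is given by (2.3) and (2.4), with the resonant products in (2.2) replaced by their limits.

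Let $Z^\eps,K^\eps,Y^\eps,v^\eps,w^\eps$ be the images of $Z,K,Y,v,w$ under $\rho_\eps*$, and let $Z_2^\eps,Z_3^\eps$ be the Wick powers of $Z^\eps$. Then
$$\beta_\eps^h(\Phi)=\la(\Delta-m)\Phi-\lambda Z_3^\eps-\lambda\cR^\eps,h\ra,\eqno(5.4)$$
$$\cR^\eps=3(Z_2^\eps w^\eps+3\lambda C_1^\eps v)-3\lambda(Z_2^\eps Y^\eps-3C_1^\eps Z)+3Z^\eps(v^\eps)^2+(v^\eps)^3.$$
Put $w^{\eps,\sharp}=w^\eps+3\lambda v\prec K^\eps$. By Lemma A.1,
$$\|w^{\eps,\sharp}-w^\sharp\|_{9/8}+\|w^\eps-w\|_{3/5}\le C\eps^\theta\big(\|w^\sharp\|_{5/4}+\|w\|_{2/3}+\|v\|_{1/3}\|K\|_{1-\kappa}\big).$$
The identities (2.4) hold for the terms with superscript $\eps$, with $C_1^\eps$ in place of $b$, if $v$ in the first line and $Z$ in the second line are left unmollified. Their right-hand sides are multilinear. So Lemmas A.1 and B.1 give, for every $p<\infty$,
$$\sup_{t\in[1,2]}\|\la\cR^\eps_t-\cR_t,h\ra\|_{L^p(\Omega)}\le C_p\eps^\theta\|h\|_*.\eqno(5.5)$$

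To prove (5.1) we use (5.4) at time $1$. The Wick cube is treated in Lemma B.2. Let $r(s)=\la\cR_1^{e^{-s}},h\ra$ with $\|h\|_*=1$. Differentiating the definitions of $\beta_\eps^h$ and $Z_3^\eps$ gives the crude bound $\|r'(s)\|_{L^p(\Omega)}\le C_pe^{10s}$. Interpolating with (5.5), we get for $s,s'\in[n,n+1]$
$$\|r(s)-r(s')\|_{L^p(\Omega)}\le C_pe^{-\theta n/2}|s-s'|^{\theta/30}.$$
Kolmogorov's criterion with $p>30/\theta$, summed over $n$, bounds $\sup_{s\ge0}|r(s)|$ in $L^2(\Omega)$. This proves (5.1).

The function in (5.2) equals $\la h,(\Delta-m)\varphi\ra-3\lambda\la(\rho_\eps*x)^2-C_0^\eps,\varphi\,\rho_\eps*h\ra$. At $x=\Phi_1$ we have
$$(\rho_\eps*x)^2-C_0^\eps=Z_2^\eps+2Z^\eps w^\eps-2\lambda Z^\eps Y^\eps+(v^\eps)^2,$$
which is bounded in $L^2(\Omega;\cC^{-1-\kappa})$. This proves (5.2).

For (5.3) put $A_t=\la\Phi_{1+t}-\Phi_1-W_{1+t}+W_1,h\ra$. Pass to the limit in (2.1) and compare with (5.4). By (5.5) and Lemma B.2,
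$$\Big\|A_t-\int_1^{1+t}\beta_\eps^h(\Phi_s)ds\Big\|_{L^2(\Omega)}\le C\eps^\theta\|h\|_*,\qquad t\le1.\eqno(5.6)$$
If $F\in L^2(\mu)$ has spectral measure $\nu_F$ with respect to $-L$, then
$$\EE\Big(\int_1^2F(\Phi_s)ds\Big)^2=\int\frac{2(z-1+e^{-z})}{z^2}\nu_F(dz)\ge c\int\frac{\nu_F(dz)}{1+z}=c\|F\|_{-1,\mu}^2.$$
Hence $\beta_\eps^h$ converges in the dual of $D(\cE)$ to some $\beta^h$, with error at most $C\eps^\theta\|h\|_*$.

It remains to identify $\beta^h$. The function $l_h=\la\cdot,h\ra$ is in $L^2(\mu)$, and by truncation $l_h\in D(\cE)$ with $Dl_h=h$. Let $g\in D(\cE)$ and $g_t=\frac1t\int_0^tP_sg\,ds$. By (5.6),
$$\beta^h(g_t)=\frac1t\EE[g(\Phi_1)A_t]=\frac1t\int g(P_tl_h-l_h)d\mu=-\cE(l_h,g_t).$$
Letting $t\to0$ gives $\beta^h(g)=-\frac12\int\partial_hg\,d\mu$, and (5.3) follows.\fin

The next lemma provides uniformly small functions whose derivatives in smooth directions are close to those of a linear function.

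\stat{Lemma 5.2} For smooth $\varphi$ there is $C_\varphi$ with the following property. For $\Lambda\ge1$ and $J\ge C_\varphi$ there is $G=G(\varphi,\Lambda,J)\in\FC$ such that for all smooth $h$
$$\|G\|_\infty\le2\Lambda J^{-1/2},\quad\|DG\|_{L^2}\le e^{3J},\quad\|\partial_hG-\la h,\varphi\ra\|_{L^2}\le C_\varphi(\Lambda^{-1}+J^{-1})\|h\|_*.$$

\prf{Proof} Let $\eps=e^{-J}$. In the sum defining $C_1^\eps$, the terms with $|k_1|,|k_2|\le c/\eps$ have numerator at least $\frac12$ if $c$ is small, and they contribute at least $c'J$. The other terms contribute $O(1)$. So $C_1^\eps\ge c'J/2$ for large $J$.

The function $G_0=-\beta_\eps^\varphi/(9\lambda^2C_1^\eps)$ is a polynomial in finitely many smooth linear functionals. By (5.1) and (5.2),
$$\|G_0\|_{L^2}\le C_\varphi J^{-1/2},\qquad\|\partial_hG_0-\la h,\varphi\ra\|_{L^2}\le C_\varphi J^{-1}\|h\|_*.$$
Also $\|DG_0\|_{L^2}\le C_\varphi e^{2J}$, since $\|\rho_\eps*x\|_\infty\le C\eps^{-1}\|x\|_{-1}$ and $\|x\|_{-1}$ has all moments.

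Let $\vartheta$ be smooth, with $0\le\vartheta'\le1$, $|\vartheta|\le2\Lambda J^{-1/2}$ and $\vartheta(z)=z$ for $|z|\le\Lambda J^{-1/2}$. By Chebyshev's inequality $\|1-\vartheta'(G_0)\|_{L^2}\le C_\varphi/\Lambda$. So $\vartheta(G_0)$ satisfies the three bounds, the second with room to spare. Multiply it by a compactly supported cutoff in its finitely many variables. The product is in $\FC$, and if the cutoff is wide enough its gradient differs from that of $\vartheta(G_0)$ by at most $1/J$ in $L^2$.\fin

\prf{Proof of Proposition 1.2} Put $G_n^\varphi=G(\varphi,n^{1/4},n)$. Then $G_n^h\to0$ uniformly and $\partial_hG_n^h\to|h|^2$ in $L^2(\mu)$, so $\partial_h$ is not closable. For $f$ as in (1.5) let $g_n=\sum_if_iG_n^{\varphi_i}$. Then $g_n\to0$ uniformly and $\partial_hg_n\to\partial_hf$ in $L^2(\mu)$ for every smooth $h$. Hence $\cE(f,g_n)=\frac12\sum_i\int f_i\partial_{\varphi_i}g_nd\mu\to\cE(f,f)$. If $f\in D(L)$, then also $\cE(f,g_n)=-\int g_nLf\,d\mu\to0$.\fin

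\section{Failure of Markov uniqueness}

Fix $f\in\FC$ and $\eta>0$. We first remove the partial derivatives of $f$ by many small corrections.

\stat{Lemma 6.1} There are functions $u_0=f,u_1,u_2,\dots$ in $\FC$ and numbers $1\le J_n\uparrow\infty$, $\alpha_n>0$, $c_n\to0$ such that for $n\ge1$:

a) $\|u_n-u_{n-1}\|_\infty\le\alpha_n$, where $\alpha_1\le\eta/8$, $\alpha_{n+1}\le\alpha_n/2$ and $\sum_n\alpha_n^2J_n<\infty$;

b) $\|Du_n\|_{L^2}\le e^{4J_n}$;

c) $\|\sup_{n'\ge n}|\partial_hu_{n'}|\|_{L^1}\le c_n\|h\|_*$ for all smooth $h$.

\prf{Proof} We construct the sequence in finite blocks $N=1,2,\dots$. Let $g$ be the last function constructed before block $N$, and write $Dg=\sum_ig_i\varphi_i$ as after (1.5). Given $\Lambda\ge1$, $q\in\mathbb N$ and a large $J$, let $G_{i,l}=G(\varphi_i,\Lambda,4^lJ)$. The block consists of
$$g^{(j)}=g-\frac1q\sum_{l=1}^j\sum_ig_iG_{i,l},\qquad j=1,\dots,q.$$
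To $u_n=g^{(j)}$ we attach $J_n=4^jJ$ and $\alpha_n=C_g\Lambda q^{-1}J_n^{-1/2}$. Here and below $C_g$ depends only on $g$. Then $\|u_n-u_{n-1}\|_\infty\le\alpha_n$, the $\alpha_n$ halve within the block, and the sum of $\alpha_n^2J_n$ over the block is $C_g^2\Lambda^2/q$. Moreover $\|Du_n\|_{L^2}\le C_g(\Lambda+e^{3J_n})$.

Since $\partial_hg=\sum_ig_i\la h,\varphi_i\ra$, we have for all $j$
$$\Big|\partial_hg^{(j)}-\Big(1-\frac jq\Big)\partial_hg\Big|\le e_N^h:=\frac1q\sum_{l=1}^q\sum_i\Big(|g_i|\,|\partial_hG_{i,l}-\la h,\varphi_i\ra|+|\partial_hg_i|\,|G_{i,l}|\Big).\eqno(6.1)$$
By Lemma 5.2, $\|e_N^h\|_{L^1}\le C_g(\Lambda^{-1}+\Lambda J^{-1/2})\|h\|_*$.

Now choose first $\Lambda$, then $q$, and then $J$ large. We can arrange that $C_g^2\Lambda^2/q\le2^{-N}$, that $\|e_N^h\|_{L^1}\le2^{-N}\|h\|_*$, and that b) holds. We can also make the first $J_n$ of the block exceed all earlier ones, and the first $\alpha_n$ at most $\alpha_{n-1}/2$ (at most $\eta/8$ if $n=1$). This gives a) and b).

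By (6.1) with $j=q$, the last function of block $N-1$ satisfies $|\partial_hg|\le e_{N-1}^h$. So $|\partial_hu_n|\le e_{N-1}^h+e_N^h$ throughout block $N$, where $e_0^h=|\partial_hf|$. Summing over the blocks gives c).\fin

Let $u=\lim u_n$. It is bounded and continuous on $E$, with $\|u-u_n\|_\infty\le2\alpha_{n+1}$. In particular $\|u-f\|_\infty\le\eta/4$. For large $s$ let $n(s)$ be the largest $n$ with $J_n\le\theta s/8$, and put $d_s=2\alpha_{n(s)+1}+1/s$. Then $d_s\to0$ and
$$\|u-u_{n(s)}\|_\infty\le d_s,\qquad d_s^{-1}\|Du_{n(s)}\|_{L^2}\le se^{\theta s/2}.\eqno(6.2)$$

\stat{Lemma 6.2} Lebesgue-almost every $c\in\R$ is \emph{good} in the sense that for all smooth $h$
$$\lim_{s\to\infty}\int_{\{|u-c|\le3d_s\}}\Big(|\beta^h_{e^{-s}}|+d_s^{-1}|\partial_hu_{n(s)}|\Big)d\mu=0.$$

\prf{Proof} Put $F_S^h=\sup_{s\ge S}(d_s|\beta^h_{e^{-s}}|+|\partial_hu_{n(s)}|)$ and $\beta^*(J)=\sup_{0\le s\le J}|\beta^h_{e^{-s}}|$. Since $s<8J_{n(s)+1}/\theta$,
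$$\sup_{s\ge S}d_s^2|\beta^h_{e^{-s}}|^2\le8\sum_{n>n(S)}\alpha_n^2\beta^*(8J_n/\theta)^2+2\sum_{2^{j+1}\ge S}4^{-j}\beta^*(2^{j+1})^2.$$
By (5.1) and Lemma 6.1 a), c), it follows that $\|F_S^h\|_{L^1}\le o(1)\|h\|_*$ as $S\to\infty$.

Let $(e_k)$ be the real Fourier basis and $F_S=\sum_k\la k\ra^{-10}F_S^{e_k}$. Then $F_S$ decreases in $S$, $\|F_S\|_{L^1}\to0$, and $F_S^h\le C_hF_S$ for every smooth $h$. Consider
$$F^*_S(c)=\sup_{d>0}\frac1d\int_{\{|u-c|\le d\}}F_Sd\mu.$$
The Hardy--Littlewood inequality for the image of $F_S\mu$ under $u$ shows that $\{F^*_S>z\}$ has Lebesgue measure at most $C\|F_S\|_{L^1}/z$. As $F^*_S$ decreases in $S$, it tends to $0$ almost everywhere. The integral in the lemma is at most $3C_hF^*_s(c)$.\fin

\stat{Proposition 6.3} Let $c_1<c_2$ be good, and suppose that $U=\{c_1<u<c_2\}$ has positive measure. Let $\mu_U=\mu(\cdot\,|U)$. Then the form $\cE^U(g,g)=\frac12\int|Dg|^2d\mu_U$ on $\FC$ is closable in $L^2(\mu_U)$. Its diffusion, started from $\mu_U$, satisfies (1.3), and the limit in (1.3) has zero quadratic variation.

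\prf{Proof} Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$\phi_s=\vartheta\Big(\frac{u_{n(s)}-c_1}{d_s}\Big)\,\vartheta\Big(\frac{c_2-u_{n(s)}}{d_s}\Big)\in\FC.$$
By (6.2), $\phi_s$ and $D\phi_s$ vanish outside $U$. Also $1_U-\phi_s$ and $D\phi_s$ vanish unless $|u-c_i|\le3d_s$ for some $i$, and $\phi_s\to1_U$ pointwise.

Suppose that $g_n\in\FC$ satisfy $g_n\to0$ and $Dg_n\to\Xi$ in $L^2(\mu_U)$. Then $\phi_sg_n\to0$ and $D(\phi_sg_n)\to\phi_s\Xi$ in $L^2(\mu)$. By Theorem 1.1, $\phi_s\Xi=0$ for all $s$, so $\Xi=0$ on $U$. Thus $\cE^U$ is well defined and closable. Let $X$ be its diffusion, started from $\mu_U$. By Theorem C.1,
$$\la X_t-X_0,h\ra=\la W_t,h\ra+A_t^{[l_h]},$$
where $A^{[l_h]}$ has zero quadratic variation. We have to show that $A^{[l_h]}$ is the limit in (1.3).

Let $\eps=e^{-s}$. By (5.3) there is $p_s\in D(\cE)$ with $\cE_1(p_s,p_s)^{1/2}\le C_he^{-\theta s}$ and
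$$\int\big(g\beta_\eps^h+\tfrac12\partial_hg\big)d\mu=\cE_1(g,p_s),\qquad g\in\FC.$$
Applying this to $\phi_sg$ we find
$$\int\big(g\beta_\eps^h+\tfrac12\partial_hg\big)d\mu_U=\int\big(g\,r_s+\la Dg,V_s\ra\big)d\mu_U,\qquad g\in\FC,\eqno(6.3)$$
where
\begin{align*}
r_s&=(1_U-\phi_s)\beta_\eps^h-\tfrac12\partial_h\phi_s+\phi_sp_s+\tfrac12\la D\phi_s,Dp_s\ra,\\
V_s&=\tfrac12(1_U-\phi_s)h+\tfrac12\phi_sDp_s.
\end{align*}
Both are square integrable, and $\|V_s\|_{L^2}\to0$ as $s\to\infty$. The first two terms of $r_s$ tend to $0$ in $L^1$ because $c_1,c_2$ are good. By (6.2), the last two have $L^1$-norm at most $C_hse^{-\theta s/2}$. So $\|r_s\|_{L^1}\to0$.

Define $y_s\in D(\cE^U)$ by $\cE_1^U(y_s,g)=\int\la Dg,V_s\ra d\mu_U$ for all $g$. Then $y_s\to0$ in $D(\cE^U)$. Identity (6.3) becomes
$$\cE^U(l_h-y_s,g)=-\int g\,(\beta_\eps^h-r_s-y_s)d\mu_U.$$
So $l_h-y_s$ is in the domain of the generator of $X$, and
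$$\int_0^t\beta_\eps^h(X_{t'})dt'-A_t^{[l_h]}=\int_0^t(r_s+y_s)(X_{t'})dt'-A_t^{[y_s]}.$$
By stationarity and (C.1), the supremum over $t\le T$ of the absolute value of the right-hand side tends to $0$ in $L^1(\Omega)$.\fin

\prf{Proof of Theorem 1.3} By Lemma 6.2 every interval contains a Cantor set of good levels. A Cantor set is a disjoint union of uncountably many Cantor sets, so we may choose it to be null for the law of $u$. Taking a finite union, we obtain a compact set $\mathcal K$ of good levels with the following properties. It has no isolated points, $\mu(u\in\mathcal K)=0$, and every component of $\R\setminus\mathcal K$ that meets the range of $u$ has length at most $\eta/2$.

Let $I_j$ be the components for which $U_j=u^{-1}(I_j)$ has positive measure. Then $\mu=\sum_j\mu(U_j)\mu_{U_j}$. Since $\mathcal K$ has no isolated points, the closed sets $S_j=u^{-1}(\bar I_j)$ are pairwise disjoint.

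Let $X^j$ be the diffusion of Proposition 6.3 for $U_j$. The open set $E\setminus S_j$ is $\mu_{U_j}$-null and hence exceptional. So $X^j$ can be restricted to an invariant Borel set $S_j'\subset S_j$ of full $\mu_{U_j}$-measure. Let $X$ follow $X^j$ when started in $S_j'$, and let all other points be traps. The sets $S_j'$ are disjoint and invariant, so $X$ is a conservative diffusion on $E$, and it is $\mu$-symmetric.

Its Dirichlet form is the direct sum $\cE'=\sum_j\mu(U_j)\cE^{U_j}$, which is quasi-regular by Theorem C.1. It agrees with $\bar\cE$ on $\FC$, so it extends $\cE$ by Theorem 1.1. This proves i).

Start $X$ from $\mu$. The index $j$ is a function of $X_0$, and conditionally on $j$ Proposition 6.3 applies. So $X$ is a weak solution whose drift has zero quadratic variation. By symmetry $(X_{T-t})_{t\le T}$ has the same law as $(X_t)_{t\le T}$. This proves ii).

The process never leaves the set $S_j$ in which it starts. Hence $|f(X_t)-f(X_0)|\le2\|u-f\|_\infty+\eta/2\le\eta$, which is iii).

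Finally take $f$ with $\cE(f,f)>0$. If only finitely many laws satisfied i) and ii), one of them would satisfy iii) for every $\eta$. Its form would vanish at $f$, contradicting i).\fin

\section{Uniqueness under the energy estimate}

\prf{Proof of Theorem 1.4} For $F\in L^2(\mu)$ let $g=(1-L)^{-1}F$. Then $\cE_1(g,g)=\|F\|_{-1,\mu}^2$ and $\int_0^tF(\Phi_s)ds=\int_0^tg(\Phi_s)ds-A_t^{[g]}$. By (C.1), $\Phi$ satisfies (1.4).

Conversely, let $X$ be a weak solution satisfying (1.4). Let $f$ be as in (1.5), and put
$$L_\eps f=\frac12\sum_{i,j}f_{ij}\la\varphi_i,\varphi_j\ra+\sum_if_i\beta_\eps^{\varphi_i}.$$
Applying (5.3) to the products $gf_i$ gives
$$\Big|\int gL_\eps f\,d\mu+\cE(f,g)\Big|\le C_f\eps^\theta\cE_1(g,g)^{1/2},\qquad g\in\FC.\eqno(7.1)$$
Define semimartingales $y_i^\eps(t)=\la X_0+W_t,\varphi_i\ra+\int_0^t\beta_\eps^{\varphi_i}(X_s)ds$. By (1.3), (1.4), (5.3) and Fatou's lemma,
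$$\EE\sup_{t\le T}|y_i^\eps(t)-\la X_t,\varphi_i\ra|\le C\eps^\theta.$$
On the other hand, $\EE\int_0^T|\beta_\eps^{\varphi_i}(X_s)|ds\le C(1+|\log\eps|)^{1/2}$ by (5.1). So in It\^o's formula for $F(y^\eps(t))$ we may replace each argument $y_i^\eps$ by $\la X,\varphi_i\ra$, with an error that tends to $0$ in probability. With the martingale $M^f_t=\int_0^t\la Df(X_s),dW_s\ra$ we get
$$f(X_t)-f(X_0)-M_t^f=\lim_{\eps\to0}\int_0^tL_\eps f(X_s)ds.$$
For $g\in D(L)$ it follows from (1.4), (7.1) and Fatou's lemma that
$$\EE\Big|f(X_t)-f(X_0)-M_t^f-\int_0^tLg(X_s)ds\Big|\le C_t\,\cE(f-g,f-g)^{1/2}.$$
By Theorem 1.1 we can let $f\to g$ in $D(\cE)$. Hence $g(X_t)-\int_0^tLg(X_s)ds$ is a martingale.

Take $g=(\alpha-L)^{-1}f$ with $\alpha>0$ and $f\in\FC$. Writing $(\mathcal F_s)$ for the filtration, we obtain
$$\int_0^\infty e^{-\alpha t}\,\EE[f(X_{s+t})|\mathcal F_s]\,dt=\int_0^\infty e^{-\alpha t}P_tf(X_s)\,dt.$$
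By uniqueness of Laplace transforms and continuity in $t$, $\EE[f(X_{s+t})|\mathcal F_s]=P_tf(X_s)$. So $X$ is a Markov process with semigroup $P_t$ and initial law $\mu$.\fin

\section*{Appendix A: Paraproduct estimates}

We write $fg=f\prec g+f\circ g+g\prec f$ for Bony's decomposition, where $f$ carries the low frequencies in $f\prec g$. We put ${\rm com}(f,g,h)=(f\prec g)\circ h-f(g\circ h)$. The following estimates are standard; see [BCD11, GIP15, CC18].

\stat{Lemma A.1} We have $\|f\prec g\|_\beta\lesssim\|f\|_\infty\|g\|_\beta$. The product $\|f\|_\alpha\|g\|_\beta$ bounds, up to a constant, $\|f\prec g\|_{\alpha+\beta}$ if $\alpha<0$ and $\|f\circ g\|_{\alpha+\beta}$ if $\alpha+\beta>0$. For $\alpha\in(0,1)$, $\nu\in[0,1]$ and a fixed smooth $\zeta$,
\begin{gather*}
\|{\rm com}(f,g,h)\|_{\alpha+\beta+\gamma}\lesssim\|f\|_\alpha\|g\|_\beta\|h\|_\gamma\quad\hbox{if }\beta+\gamma<0<\alpha+\beta+\gamma,\\
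\|\zeta(f\prec g)-(\zeta f)\prec g\|_{\alpha+\beta}\lesssim\|f\|_\alpha\|g\|_\beta,\qquad\|\rho_\eps*g-g\|_{\beta-\nu}\lesssim\eps^\nu\|g\|_\beta,\\
\|\rho_\eps*(f\prec g)-f\prec(\rho_\eps*g)\|_{\alpha+\beta-\nu}\lesssim\eps^\nu\|f\|_\alpha\|g\|_\beta.
\end{gather*}

For an interval $I$ of length at most $2$ let $\|f\|_I=\sup_I\|f\|_{1/3}+\|f\|_{C^{1/6}(I;L^\infty)}$. The constants below do not depend on $I$.

\stat{Lemma A.2} For $\alpha>\beta$ and $t\le2$ we have $\|e^{t\Delta}f\|_\alpha\lesssim t^{-(\alpha-\beta)/2}\|f\|_\beta$, and $\cC^0$ may be replaced by $L^\infty$ on either side. If $\cL f=G_1+G_2$ on $I=[s,t]$, then
$$\|f\|_I\lesssim\|f_s\|_{1/3}+|I|^{5/6}\sup_I\|G_1\|_\infty+\sup_I\|G_2\|_{-5/3}.$$

\stat{Lemma A.3} ([GIP15, Lemma 5.1]) There is a time-averaged paraproduct $\pp$ on $I$ such that
$$\sup_I\big(\|f\pp g-f\prec g\|_{\beta+\frac13}+\|\cL(f\pp g)-f\prec\cL g\|_{\beta-\frac53}\big)\lesssim\|f\|_I\sup_I\big(\|g\|_\beta+\|\cL g\|_{\beta-2}\big).$$

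\section*{Appendix B: Rates for the stochastic terms}

We use the notation of Section 5 and the method of [MWX17]. The Fourier modes $\hat Z(t,k)$ have covariance $e^{-|t-s|\la k\ra^2}/(2\la k\ra^2)$. Suppose that a spatially stationary distribution $F$ lies in finitely many Wiener chaoses and that $\EE|\hat F(k)|^2\le c^2\la k\ra^{-3-2\alpha}$. Then its norm in $L^p(\Omega;\cC^{\alpha'})$ is $\lesssim c$ for all $\alpha'<\alpha$ and $p<\infty$ [MWX17].

\stat{Lemma B.1} Fix a time and $p<\infty$. The terms $Z^\eps$, $Z_2^\eps$, $K^\eps$, $Y^\eps$, $Y^\eps\circ Z^\eps$ and $K^\eps\circ Z_2^\eps-C_1^\eps$ converge to the limits of the corresponding terms of (2.2), in the norms used there, with error $O(\eps^\theta)$ in $L^p(\Omega)$. The same holds for $Y^\eps\circ Z_2^\eps-3C_1^\eps Z$ tested against $h$, with error $O(\eps^\theta\|h\|_*)$.

\prf{Proof} The chaos kernels of the limits are those of the $\eps$-terms with $\hat\rho$ replaced by $1$. We use $|1-\hat\rho(\eps k)|\lesssim\eps^\theta\la k\ra^\theta$ throughout. Write $Z_1=Z$, $\mathcal I_2=K$, $\mathcal I_3=Y$. The $k$-th Fourier coefficient of $Z_i$ has variance $\lesssim S_i(k):=\la k\ra^{i-3}$ for $i=1,2$, and that of $\mathcal I_j$ has variance $\lesssim\la k\ra^{j-7}$. For the errors these bounds acquire a factor $\eps^{2\theta}\la k\ra^{2\theta}$. This settles the first four terms.

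The others come from $\mathcal I_j\circ Z_i$ with $(i,j)=(1,3),(2,2),(2,3)$. In a resonant product at frequency $k$ both factors have frequency $\gtrsim\la k\ra$. So the error in the component without contractions has variance
$$\lesssim\eps^{2\theta}\sum_{\la p\ra\gtrsim\la k\ra}\la p\ra^{i+j-10+2\theta}\lesssim\eps^{2\theta}\la k\ra^{i+j-7+2\theta}.$$
For one contraction, at frequency $l$, we apply Minkowski's inequality in the time integral. With $S_0(p)=1_{\{p=0\}}$, the variance of the error is
$$\lesssim\eps^{2\theta}\sum_{p+q=k}S_{i-1}(p)S_{j-1}(q)\Big(\sum_l\la l\ra^{-2}(\la l\ra+\la q\ra+\la k\ra)^{\theta-2}\Big)^2\lesssim\eps^{2\theta}\la k\ra^{i+j-7+2\theta},$$
because the inner sum is $\lesssim(\la q\ra+\la k\ra)^{\theta-1}$. These bounds suffice since $\theta<\kappa$.

Two contractions give exactly $C_1^\eps$ for $(2,2)$. For $(2,3)$, after subtracting $3C_1^\eps Z$, they give at time $0$ and frequency $k$ a constant times
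$$\sum_{k_1,k_2}\frac{\hat\rho(\eps k_1)\hat\rho(\eps k_2)}{\la k_1\ra^2\la k_2\ra^2}\int_0^\infty e^{-sn^2}\Upsilon_s\,ds,$$
$$\Upsilon_s=\varpi\,\hat\rho(\eps(k-l))e^{-s\la k-l\ra^2}\hat Z(-s,k)-\hat\rho(\eps l)e^{-s\la l\ra^2}\hat Z(0,k).$$
Here $l=k_1+k_2$, $n^2=\la k_1\ra^2+\la k_2\ra^2$, and $\varpi$ is the symbol of $\circ$ at $(k-l,l)$, so that $|\varpi-1|\lesssim|k|/\la l\ra$. We have
$$\|\Upsilon_s\|_{L^2(\Omega)}\lesssim\la k\ra^2\big(\la l\ra^{-1}+\eps+s\la l\ra+s^{1/2}\big),$$
and $\la l\ra\lesssim n\lesssim1/\eps$ for the nonzero summands. Apart from the factor $\la k_1\ra^{-2}\la k_2\ra^{-2}$, each summand thus has norm $\lesssim\la k\ra^2n^{-2}\la l\ra^{-1}$, also for $\eps=0$. It differs from its value at $\eps=0$ by $\lesssim\eps\la k\ra n^{-1}$. By interpolation the total error is
$$\lesssim\eps^{1/4}\la k\ra^2\sum_{k_1,k_2}\la k_1\ra^{-2}\la k_2\ra^{-2}n^{-7/4}\la l\ra^{-3/4}\lesssim\eps^{1/4}\la k\ra^2\sum_l\la l\ra^{-7/2}\lesssim\eps^{1/4}\la k\ra^2.$$
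Finally $\sum_k\la k\ra^2|\hat h(k)|\lesssim\|h\|_*$.\fin

\stat{Lemma B.2} At a fixed time, $\|\sup_{e^{-J}\le\eps\le1}|\la Z_3^\eps,h\ra|\|_{L^2(\Omega)}\le C\sqrt J|h|$ for $J\ge1$. For $t\le1$ the integral $\int_1^{1+t}\la Z_3^\eps,h\ra ds$ converges in $L^2(\Omega)$ with error $O(\eps^{1/2}|h|)$. The same integral of the process $Z_3$ of Section 2 has the same limit as $\delta\to0$, and its second moment is at most $Ct^{3/2}|h|^2$.

\prf{Proof} Call $\{e^j\le\max_i\la k_i\ra<e^{j+1}\}$ the $j$-th shell. The sum of $\prod_{i=1}^3\la k_i\ra^{-2}$ over the triples in one shell with $k_1+k_2+k_3=k$ is bounded uniformly in $j$ and $k$. So the $j$-th shell contributes $\lesssim\min(t^2,te^{-2j})|h|^2\le t^{3/2}e^{-j}|h|^2$ to the second moment of either time integral. For the error in $\eps$ there is an extra factor $\min(1,\eps e^j)^2$. This and dominated convergence prove the claims about the integrals.

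On the $j$-th shell, $\prod_i\hat\rho(e^{-s}k_i)$ is bounded and its derivative in $s$ is $\lesssim e^{-|s-j|}$. Summing over $j$, we see that $z(s)=\la Z_3^{e^{-s}},h\ra$ satisfies $\EE|z(s)-z(s')|^2\lesssim|s-s'||h|^2$. Also $\EE z(0)^2\lesssim|h|^2$. The first claim follows from Gaussian hypercontractivity and Kolmogorov's criterion, applied to $J^{-1/2}z(J\cdot)$ on $[0,1]$.\fin

\section*{Appendix C: Gradient Dirichlet forms}

The following facts are taken from [MR92, Chapters IV--VI] and [FOT94, Chapter 5]. Full support of the measure is often assumed in this context to make the form well defined on $L^2$-classes. Here that property is part of closability.

\stat{Theorem C.1} Let $\nu$ be a probability measure on $E$.

i) Suppose that $\cE^\nu(g,g)=\frac12\int|Dg|^2d\nu$ on $\FC$ is closable in $L^2(\nu)$. Then its closure is a quasi-regular local Dirichlet form, properly associated with a conservative diffusion $X$. Start $X$ from $\nu$. For quasi-continuous $g\in D(\cE^\nu)$ one has the Fukushima decomposition
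$$g(X_t)-g(X_0)=M_t^{[g]}+A_t^{[g]}.$$
Here $M^{[g]}$ is a continuous martingale with bracket $\int_0^t|Dg|^2(X_s)ds$, and $A^{[g]}$ has zero energy and hence zero quadratic variation. Both are linear in $g$. If $g$ is in the domain of the generator $L^\nu$, then $A_t^{[g]}=\int_0^tL^\nu g(X_s)ds$. The Lyons--Zheng decomposition and Doob's inequality give
$$\EE\sup_{t\le T}|A_t^{[g]}|^2\le CT\,\cE^\nu(g,g).\eqno({\rm C}.1)$$
If all $l_h=\la\cdot,h\ra$ are in $L^2(\nu)$, then by L\'evy's theorem $M_t^{[l_h]}=\la W_t,h\ra$ for a cylindrical Wiener process $W$.

ii) The Dirichlet form of a $\nu$-symmetric right process on $E$ is quasi-regular.

\begin{thebibliography}{FCWD26}
\bibitem[A+26]{A26} M. Abouzaid et al., First Proof, arXiv:2602.05192.
\bibitem[ALZ06]{ALZ} S. Albeverio, S. Liang, B. Zegarlinski, Remark on the integration by parts formula for the $\Phi^4_3$-quantum field model, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 9 (2006), 149--154.
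\bibitem[AR91]{AR} S. Albeverio, M. R\"ockner, Stochastic differential equations in infinite dimensions: solutions via Dirichlet forms, Probab. Theory Related Fields 89 (1991), 347--386.
\bibitem[BCD11]{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, Fourier Analysis and Nonlinear Partial Differential Equations, Springer, 2011.
\bibitem[CC18]{CC} R. Catellier, K. Chouk, Paracontrolled distributions and the 3-dimensional stochastic quantization equation, Ann. Probab. 46 (2018).
\bibitem[DD03]{DD03} G. Da Prato, A. Debussche, Strong solutions to the stochastic quantization equations, Ann. Probab. 31 (2003), 1900--1916.
\bibitem[DD20]{DD20} G. Da Prato, A. Debussche, Gradient estimates and maximal dissipativity for the Kolmogorov operator in $\Phi^4_2$, Electron. Commun. Probab. 25 (2020).
\bibitem[DHYZ25]{DHYZ} P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.
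\bibitem[FCWD26]{FCWD} S. Fan, Y. Chen, L. Wang, J. Duan, Relaxation and steady-state entropy production for Langevin SPDEs: a Dirichlet-form approach, arXiv:2609.18201.
\bibitem[FOT94]{FOT} M. Fukushima, Y. Oshima, M. Takeda, Dirichlet Forms and Symmetric Markov Processes, de Gruyter, 1994.
\bibitem[GH21]{GH} M. Gubinelli, M. Hofmanov\'a, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, Comm. Math. Phys. 384 (2021).
\bibitem[GIP15]{GIP} M. Gubinelli, P. Imkeller, N. Perkowski, Paracontrolled distributions and singular PDEs, Forum Math. Pi 3 (2015).
\bibitem[GP18]{GP18} M. Gubinelli, N. Perkowski, Energy solutions of KPZ are unique, J. Amer. Math. Soc. 31 (2018).
\bibitem[GP20]{GP20} M. Gubinelli, N. Perkowski, The infinitesimal generator of the stochastic Burgers equation, Probab. Theory Related Fields 178 (2020).
\bibitem[GPP24]{GPP} L. Gr\"afner, N. Perkowski, S. Popat, Energy solutions of singular SPDEs on Hilbert spaces with applications to domains with boundary conditions, arXiv:2411.07680.
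\bibitem[Hai14]{Hai} M. Hairer, A theory of regularity structures, Invent. Math. 198 (2014), 269--504.
\bibitem[HKN24]{HKN} M. Hairer, S. Kusuoka, H. Nagoji, Singularity of solutions to singular SPDEs, arXiv:2409.10037.
\bibitem[HL15]{HL} M. Hairer, C. Labb\'e, A simple construction of the continuum parabolic Anderson model on $\R^2$, Electron. Commun. Probab. 20 (2015).
\bibitem[HM18]{HM} M. Hairer, K. Matetski, Discretisations of rough stochastic PDEs, Ann. Probab. 46 (2018).
\bibitem[HS22]{HS} M. Hairer, P. Sch\"onbauer, The support of singular stochastic partial differential equations, Forum Math. Pi 10 (2022).
\bibitem[JP23]{JP} A. Jagannath, N. Perkowski, A simple construction of the dynamical $\Phi^4_3$ model, Trans. Amer. Math. Soc. 376 (2023).
\bibitem[KT22]{KT} F. Kunick, P. Tsatsoulis, Gradient-type estimates for the dynamic $\varphi^4_2$-model, arXiv preprint (2022).
\bibitem[LY16]{LY} L. Li, J. Ying, Regular Dirichlet extensions of one-dimensional Brownian motion, arXiv:1606.00630.
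\bibitem[MoW20]{MoW} A. Moinat, H. Weber, Space-time localisation for the dynamic $\Phi^4_3$ model, Comm. Pure Appl. Math. 73 (2020).
\bibitem[MR92]{MR} Z. M. Ma, M. R\"ockner, Introduction to the Theory of (Non-Symmetric) Dirichlet Forms, Springer, 1992.
\bibitem[MW17]{MW} J.-C. Mourrat, H. Weber, The dynamic $\Phi^4_3$ model comes down from infinity, Comm. Math. Phys. 356 (2017).
\bibitem[MWX17]{MWX} J.-C. Mourrat, H. Weber, W. Xu, Construction of $\Phi^4_3$ diagrams for pedestrians, in: From Particle Systems to Partial Differential Equations, Springer, 2017.
\bibitem[Nag26]{Nag} H. Nagoji, Maximal dissipativity for the Dirichlet operator associated to the dynamical $\Phi^4$ model on the plane, arXiv:2611.19677.
\bibitem[PW81]{PW} G. Parisi, Y. S. Wu, Perturbation theory without gauge fixing, Sci. Sinica 24 (1981), 483--496.
\bibitem[RZZ17]{RZZ} M. R\"ockner, R. Zhu, X. Zhu, Restricted Markov uniqueness for the stochastic quantization of $P(\Phi)_2$ and its applications, J. Funct. Anal. 272 (2017), 4263--4303.
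\bibitem[ZZ18]{ZZ} R. Zhu, X. Zhu, Dirichlet form associated with the $\Phi^4_3$ model, Electron. J. Probab. 23 (2018); numbering as in arXiv:1703.09987.
\bibitem[ZZ18a]{ZZa} R. Zhu, X. Zhu, Lattice approximation to the dynamical $\Phi^4_3$ model, Ann. Probab. 46 (2018).
\end{thebibliography}
\end{document}
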